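\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Arithmetic length spectra and prime orbit theorems]{Arithmetic length spectra and prime orbit theorems on conformally compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

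\begin{abstract}
Rowlett, Su\'arez-Serrato and Tapie proved weighted prime orbit theorems on negatively curved conformally compact manifolds whose length spectrum is non-arithmetic, a hypothesis which has been conjectured to hold always. We remove this hypothesis, and obtain a zero-free region and an error term for every H\"older weight, when the pressure of $-\frac12$ times the Sinai-Bowen-Ruelle potential is positive. We then disprove the conjecture. In every dimension at least three, there are conformally compact manifolds with non-Abelian fundamental group and curvature arbitrarily close to $-1$ whose length spectrum is arithmetic. The construction shows that the constant $\frac12$ is optimal in each of these dimensions.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{conformally compact} manifold is the interior of a compact manifold with boundary, with a metric which blows up at the boundary like the Poincar\'e metric of the ball. If its curvature is negative, then it is \emph{convex co-compact} \cite[Theorem 1.1]{rst}, so its closed geodesics are the periodic orbits of an Axiom A flow. In constant curvature they were counted by Perry \cite{perry} with spectral methods. In variable curvature, Rowlett, Su\'arez-Serrato and Tapie \cite[Theorems 1.2--1.4]{rst}, building on Parry and Pollicott \cite{pp83}, showed that the weighted zeta functions have a single pole on their critical line, and they deduced weighted prime orbit theorems.

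These theorems give no error term. They also assume that the length spectrum is \emph{non-arithmetic}, which means that it is not contained in a discrete subgroup of $\R$. By Dal'Bo \cite{dal00}, this is equivalent to the topological mixing of the geodesic flow on its non-wandering set. It has been conjectured that every non-elementary manifold with pinched negative curvature has this property; see \cite[\S 3]{rst} and \cite[\S 8.1]{pps}. The conjecture is known for surfaces \cite{dal99}, for locally symmetric spaces \cite{kim}, when there is a cusp \cite{dp}, and when the limit set is not totally disconnected \cite{bou}. The general case is recorded as open in 2026 in \cite{ck}.

Later results do not dispense with such a hypothesis. For smooth weights, the zeta functions continue meromorphically to the plane by the work of Dyatlov and Guillarmou \cite{dg}, but this does not locate their poles. Exponential error terms were obtained by Naud \cite{naud} for hyperbolic surfaces, and by Stoyanov \cite{st} under non-integrability and regularity conditions. The polynomial error terms of Pollicott and Sharp \cite{ps} for general hyperbolic flows require a Diophantine condition on the lengths.

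In this paper we find the threshold above which the hypothesis can be removed. The dynamical background is collected in \S 2.

Let $\cL$, $\cL_p$ and $\cL_T$ be the sets of closed geodesics, of primitive ones, and of those of length $l(\gamma)\le T$. For a real H\"older potential $W$ on the non-wandering set, let $\wp(W)$ be its pressure, and put
$$U(\gamma)=\int_\gamma W,\qquad Z_U(s)=\exp\Big(\sum_{\gamma\in\cL_p}\sum_{k\ge1}\frac1k e^{-ksl(\gamma)+kU(\gamma)}\Big).$$
We write $W_{SBR}$ for the Sinai-Bowen-Ruelle potential. In \S 3 we prove the following.

\begin{theorem}[Weighted Prime Orbit Theorem with error term]\label{th:WPOT}
Let $(M,g)$ be a conformally compact manifold with negative sectional curvatures, or more generally a convex co-compact manifold, with non-Abelian fundamental group. Assume that $\wp(-\frac12W_{SBR})>0$. Then the length spectrum is non-arithmetic. Moreover, for every H\"older potential $W$ there are $c,N,\delta>0$ such that $Z_U$ extends to
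$$\Re s>\wp(W)-c(1+|\Im s|)^{-N}$$
as an analytic non-vanishing function, apart from a simple pole at $\wp(W)$. If $\wp(W)>0$, then
$$\sum_{\gamma\in\cL_T}e^{U(\gamma)}=\frac{e^{\wp(W)T}}{\wp(W)T}\big(1+O(T^{-\delta})\big)\quad\text{when }T\to\infty.$$
\end{theorem}

No restriction is placed on the pinching constants. If $\dim M=n+1$ and $K_g\ge-b^2$, the assumption holds as soon as the topological entropy satisfies $h(g)>nb/2$. The assumption $\wp(-\frac12W_{SBR})>0$ is already made in the counting estimate of \cite[Theorem 1.4]{rst} for the weight of Guillarmou and Naud \cite{gn}. That estimate therefore loses a hypothesis and gains an error term.

\begin{cor}\label{cor:GN}
Let $(M,g)$ be as in Theorem \ref{th:WPOT}, let $P=\wp(-\frac12W_{SBR})>0$, and let $\cP_\gamma$ be the linearized Poincar\'e map of $\gamma$. Then for some $\delta>0$,
$$\sum_{\gamma\in\cL_T}|\det(I-\cP_\gamma)|^{-1/2}=\frac{e^{PT}}{PT}\big(1+O(T^{-\delta})\big).$$
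\end{cor}

In \S 4 we show that the conjecture is false, and that no pinching condition can save it.

\begin{theorem}\label{th:Arith}
Let $\Sigma=\bbH^2/\Gamma$ be any oriented convex co-compact hyperbolic surface of infinite area with $\Gamma$ non-Abelian, and let $n\ge2$. The hyperbolic metric of $\bbH^{n+1}/\Gamma$ has smooth, compactly supported, arbitrarily $C^2$-small perturbations whose length spectrum is arithmetic.
\end{theorem}

These metrics are conformally compact, and their geodesic flows are not topologically mixing on the non-wandering set. If the lengths lie in $c\Z$, then $Z_U$ has period $2\pi i/c$, and the counting functions are constant on intervals of length $c$. Thus Theorems 1.2 and 1.3 of \cite{rst} are false without their hypothesis on the length spectrum.

In \S 5 we deduce that the constant $\frac12$ in Theorem \ref{th:WPOT} cannot be lowered. This holds for the main term, and it holds for the error term even if non-arithmeticity is assumed.

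\begin{theorem}\label{th:Sharp}
Let $n\ge2$ and $0\le t<\frac12$. Among the conformally compact $(n+1)$-manifolds with negative sectional curvatures, non-Abelian fundamental group and $\wp(-tW_{SBR})>0$, there exist:
\begin{enumerate}
\item one whose length spectrum is arithmetic;
\item for any positive function $\varrho$ decreasing to $0$, one whose length spectrum is non-arithmetic and for which $hTe^{-hT}\#\cL_T-1$ is not $O(\varrho(T))$, where $h$ is the entropy.
\end{enumerate}
\end{theorem}

\section{The geodesic flow on convex co-compact manifolds}
A complete manifold $(M,g)$ with pinched negative curvature is \emph{convex co-compact} if its convex core is compact. We always assume that $\pi_1(M)$ is not Abelian. Let $\pi:SM\to M$ be the unit tangent bundle with the Sasaki metric, and let $\Phi_t$ be the geodesic flow. The non-wandering set $\Omega=\Omega(g)$ consists of the vectors whose lifted geodesics have both end points in the limit set. It is a basic hyperbolic set, invariant under $v\mapsto-v$; see \cite[\S\S 2--3]{rst}. Over $\Omega$ we have the invariant splitting $T(SM)=E^u\oplus E^s\oplus E^0$, where $E^0$ is the flow direction. We denote the first two projections by $\Pi^u$ and $\Pi^s$.

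For nearby $v,w\in SM$ we write $w-v=\exp_v^{-1}w\in T_v(SM)$. If $v,w\in\Omega$, let $w^u\in W^u_{loc}(v)\cap\Omega$ be the vector with the same forward end point as $w$. Let $w^s\in W^s_{loc}(v)\cap\Omega$ be the one with the same backward end point as $w$. The local leaves are uniformly transverse and vary continuously in the $C^1$ topology. Hence, uniformly as $d(v,w)\to0$,
\begin{equation}\label{eq:prod}
w^u-v=\Pi^u(w-v)+o(d(v,w)),\qquad w^s-v=\Pi^s(w-v)+o(d(v,w)).
\end{equation}

The flow preserves the contact form $\alpha$, whose kernel is $E^u\oplus E^s$, and $d\alpha$ is a non-degenerate pairing between $E^u$ and $E^s$. Let $v^u\in W^u_{loc}(v)\cap\Omega$ and $v^s\in W^s_{loc}(v)\cap\Omega$. Their \emph{temporal distance} $\Delta(v^u,v^s)$ is the small number $\Delta$ such that $\Phi_\Delta W^s_{loc}(v^u)$ meets $W^u_{loc}(v^s)$. The next lemma is well known; see \cite{kb} and \cite[Appendix B]{liv}.

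\begin{lemma}\label{lem:Stokes}
If $v^u$ and $v^s$ are within distance $r$ of $v$, then $|\Delta(v^u,v^s)|=|d\alpha(v^u-v,v^s-v)|+o(r^2)$.
\end{lemma}
\begin{proof}
The definition gives a loop through $v$, $v^u$ and $v^s$ made of two unstable arcs, two stable arcs and an orbit segment. The integral of $\alpha$ over it is $\pm\Delta$. In a chart magnified by $1/r$, the loop is piecewise $C^1$-close to the parallelogram spanned by $(v^u-v)/r$ and $(v^s-v)/r$. The claim follows from Stokes' formula.
\end{proof}

\subsection{Entropy and pressure}
The \emph{pressure} of a H\"older potential $W$ is $\wp(W)=\sup_\mu(h_\mu+\int W\,d\mu)$, where $\mu$ ranges over the invariant probability measures on $\Omega$. The entropy $h(g)=\wp(0)$ is the exponential growth rate of $\#\cL_T$. The supremum is attained by a unique measure, the \emph{equilibrium state}, which is ergodic, fully supported and of positive entropy \cite{br}. In particular, there is $\eps_0>0$ with
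\begin{equation}\label{eq:gap}
U(\gamma)\le(\wp(W)-\eps_0)\,l(\gamma)\quad\text{for all }\gamma\in\cL.
\end{equation}
The potential $W_{SBR}$ is the H\"older function on $\Omega$ defined by
$$\Jac(d\Phi_T|E^u_v)=\exp\int_0^TW_{SBR}(\Phi_tv)\,dt.$$

\subsection{Symbolic dynamics}\label{sec:symb}
We use the following standard facts from \cite{bow}, \cite{br} and \cite[Chapters 1, 2, 6, 9]{pp90}. A Markov family of rectangles codes the flow on $\Omega$ by a suspension over an irreducible subshift of finite type $\sigma$. We may assume that $\sigma$ is aperiodic. Indeed, inserting flow translates of a rectangle which lies off a shortest cycle produces two cycles of coprime lengths.

Fix $W$ and let $P=\wp(W)$. Let $\tau$ be the return time and $\varphi$ the integral of $W$ up to the next return. After adding coboundaries, both are functions on the one-sided shift with finite seminorm $|\cdot|_\theta$, for some $\theta\in(0,1)$. Here $|f|_\theta$ is the least constant such that $|f(x)-f(y)|\le|f|_\theta\theta^k$ whenever $x$ and $y$ share their first $k\ge1$ symbols. We may also arrange that the transfer operators
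$$L_sf(x)=\sum_{\sigma y=x}e^{\varphi(y)-s\tau(y)}f(y)$$
satisfy $L_P1=1$. We write $\tau_m$ and $\varphi_m$ for Birkhoff sums, and $Z_m(s)=\sum_{\sigma^mx=x}e^{\varphi_m(x)-s\tau_m(x)}$.
\begin{enumerate}
\item[(S1)] We have $Z_m(P)\to1$. For $|b|\ge1$, we have $|L_{P+ib}^mf|_\theta\le C_1|b|\,|f|_\infty+\theta^m|f|_\theta$.
\item[(S2)] The function $\log Z_U(s)-\sum_mZ_m(s)/m$ is analytic and bounded on a half-plane $\Re s>P-\eps_1$, with $\eps_1>0$. If the length spectrum is non-arithmetic, then $Z_U$ is analytic and non-vanishing near $\{\Re s\ge P\}$, apart from a simple pole at $P$.
\item[(S3)] Let $x^1,x^2$ be one-sided sequences with the same first symbol, and let $y^1,y^2$ be two pasts which may precede them. Write $y^i_m$ for the last $m$ symbols of $y^i$. Then
$$\sum_{i,j=1}^2(-1)^{i+j}\tau_m(y^i_mx^j)=\Delta+O(\theta^m),$$
where $\pm\Delta$ is the temporal distance of the quadrilateral formed by the four orbits coded by the sequences $y^ix^j$ (see \cite{dol}).
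\end{enumerate}

Let $\cD$ be the set of numbers $|\Delta|$ which occur in (S3). Let $\cO\subset\Omega$ be the union of the relative interiors of the flow boxes over the rectangles. It has full measure for every equilibrium state \cite{br}. If $v\in\cO$ and $v^u,v^s$ are close enough to $v$, then all three lie in one flow box, so that $|\Delta(v^u,v^s)|\in\cD$.

\section{Zeta functions and counting estimates with error term}
We first show that the assumption on the pressure forces temporal distances to occur at every scale. The argument refines the proof of Ruelle's entropy inequality \cite{ru78}. At a scale where no temporal distance is visible, $\Omega$ is nearly isotropic for $d\alpha$, and this gains a factor of two in that inequality.

\begin{prop}\label{prop:scales}
If $\wp(-\frac12W_{SBR})>0$, there is $c_0>0$ such that $\cD\cap[c_0t,t]\ne\emptyset$ for all small $t>0$.
\end{prop}
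\begin{proof}
Otherwise there are $t_k\to0$ and $c_k\to0$ with $\cD\cap[c_kt_k,t_k]=\emptyset$. Define $r_k$ by $r_k^2=\sqrt{c_k}\,t_k$. Then
\begin{equation}\label{eq:Oo}
\text{every sequence in $\cD$ which is $O(r_k^2)$ is $o(r_k^2)$.}
\end{equation}
Let $\mu$ be the equilibrium state of $-\frac12W_{SBR}$. Fix $T>0$ and put $F=\Phi_T$. The constants $C$ below do not depend on $T$ or $k$.

Let $\xi_k$ be a Borel partition of $\Omega$ into the Voronoi cells of a maximal $r_k$-separated set. The cells have diameter at most $2r_k$, and a ball of radius $r_k$ meets at most $C$ of them. Let $N_k^\pm(v)$ be the number of cells which meet $F^{\pm1}(\xi_k(v))$. These numbers are bounded in terms of $T$ alone. We have
$$h_\mu(F,\xi_k)\le H_\mu(F^{\mp1}\xi_k\,|\,\xi_k)\le\int\log N_k^\pm\,d\mu,$$
and $h_\mu(F,\xi_k)\to Th_\mu$ because the diameters tend to zero. By the invariance of $\mu$ and Fatou's lemma,
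\begin{equation}\label{eq:Ruelle}
2Th_\mu\le\int\limsup_{k\to\infty}\log\big(N_k^+(v)N_k^-(Fv)\big)\,d\mu(v).
\end{equation}

Fix $v\in\cO$ and a subsequence which realizes the upper limit. Choose $R=R(T)$ such that the closed ball $B(v,Rr_k)$ contains $\xi_k(v)$ and $F^{-1}\xi_k(Fv)$. Along a further subsequence, the sets
$$\{(w-v)/r_k:\ w\in\Omega\cap B(v,Rr_k)\}$$
converge in the Hausdorff metric to a set $X\subset T_v(SM)$. By \eqref{eq:prod}, Lemma \ref{lem:Stokes} and \eqref{eq:Oo}, we have $d\alpha(\Pi^ux,\Pi^sx')=0$ for all $x,x'\in X$. Let $V^u$ be the span of $\Pi^uX$, and let $V^s\subset E^s_v$ be its annihilator for $d\alpha$. Then
$$X\subset V:=V^u\oplus V^s\oplus E^0_v.$$

After magnification by $1/r_k$, the sets $F\xi_k(v)$ accumulate inside the image under $dF$ of the ball of radius $2$ in $V$. The norm of $dF$ on $V^s\oplus E^0_v$ is at most $C$, and its singular values on $V^u$ are at least $1/C$. So this image is covered by $C\Jac(dF|V^u)$ unit balls. In the same way, the magnified sets $F^{-1}\xi_k(Fv)$ accumulate inside $\{x\in V:|dFx|\le2\}$, which is covered by $C\Jac(dF|V^s)^{-1}$ unit balls.

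The invariant form $d\alpha$ identifies $V^s$ with the dual of $E^u_v/V^u$. The distortion of this identification is bounded, uniformly in the point and in the subspace. Hence $\Jac(dF|V^s)^{-1}$ is at most $C$ times the Jacobian of the induced map $E^u_v/V^u\to E^u_{Fv}/dF(V^u)$. For large $k$ in the subsequence we obtain
$$N_k^+(v)N_k^-(Fv)\le C\,\frac{\Jac(dF|V^u)}{\Jac(dF|V^s)}\le C\Jac(dF|E^u_v).$$
Now \eqref{eq:Ruelle} gives $2Th_\mu\le T\int W_{SBR}\,d\mu+\log C$. Letting $T\to\infty$, we find $\wp(-\frac12W_{SBR})\le0$, a contradiction.
\end{proof}

To pass from Proposition \ref{prop:scales} to the zeta function, we follow the method of Dolgopyat \cite{dol} and of Pollicott and Sharp \cite{ps}. We give the argument because our hypothesis is different and we need weights.

\begin{lemma}\label{lem:Zm}
Assume that $\wp(-\frac12W_{SBR})>0$, and let $W$ and $P$ be as in \S\ref{sec:symb}. There are $C,N>0$ such that, for $|b|$ large, $|a|\le|b|^{-N}$ and $m\ge1$,
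$$|Z_m(P+a+ib)|\le C|b|\exp(-m|b|^{-N}).$$
\end{lemma}
\begin{proof}
Put $L=L_{P+ib}$ and $\|f\|=\max\big(|f|_\infty,\frac{1-\theta}{2C_1|b|}|f|_\theta\big)$. Let $\|f\|\le1$. By (S1), for every $m\ge1$ we have $\|L^mf\|\le1$, and the second term in $\|L^mf\|$ is at most $\frac{1+\theta}2$.

By Proposition \ref{prop:scales}, we can choose $x^j,y^i$ as in (S3) with $c_0\le|b\Delta|\le1$. Take $m=O(\log|b|)$ with $\theta^m\le|b|^{-2}$, and let $z_{ij}$ be the value of $e^{-ib\tau_m}f$ at $y^i_mx^j$. Since $f(y^i_mx^1)-f(y^i_mx^2)=O(|b|^{-1})$, we have
$$z_{11}z_{22}=e^{-ib\Delta}z_{12}z_{21}+O(|b|^{-1}).$$
Hence either some $|z_{ij}|\le\frac12$, or $|z_{1j}-z_{2j}|\ge c$ for some $j$, where $c>0$ depends only on $c_0$. Now $L^mf(x^j)$ is a convex combination of points of the unit disc, in which $z_{1j}$ and $z_{2j}$ have coefficients at least $e^{-Cm}$. So $|L^mf(x^j)|\le1-2|b|^{-N_0}$ for some $j$, with $N_0$ independent of $b$ and $f$.

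It follows that $|L^mf|\le1-|b|^{-N_0}$ on a cylinder of length $O(\log|b|)$. By aperiodicity, every point has a preimage of order $m'=O(\log|b|)$ in this cylinder, and its coefficient in $L^{m'}$ has modulus at least $e^{-Cm'}$. Therefore $\|L^{m+m'}\|\le1-|b|^{-N_1}$ for some $N_1$. For $s=P+a+ib$ with $|a|\le1$, we have $\|L_s-L\|\le C|a|$. We conclude that
$$\|L_s^m\|\le C\exp(-m|b|^{-N_1-1})\quad\text{for all }m\ge1\text{ and }|a|\le|b|^{-N_1-1}.$$

Let $1\le k\le m$, and choose a point $x_I$ in each cylinder $I$ of length $k$. The $\sigma^m$-preimages of $x_I$ in $I$ correspond bijectively to the fixed points of $\sigma^m$ in $I$, and corresponding points share $m+k$ symbols. Hence
$$\Big|Z_m(s)-\sum_I(L_s^m\mathbf 1_I)(x_I)\Big|\le C|b|\theta^ke^{Cm|a|}.$$
We also have $\sum_I\|\mathbf 1_I\|\le C^k$. Taking $k=\lceil m|b|^{-N_1-2}\rceil$ proves the lemma with $N=N_1+3$.
\end{proof}

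\subsection{Proof of Theorem \ref{th:WPOT}}
For $a\ge0$ we have the trivial bound $|Z_m(P+a+ib)|\le Ce^{-cam}$. Combined with Lemma \ref{lem:Zm} and (S2), it shows that $\log Z_U(P+a+ib)$ is analytic and $O(|b|^{N+1})$ for $|b|$ large and $a>-|b|^{-N}$.

By (S1) and (S2), $Z_U(s)\to\infty$ as $s\downarrow P$. If the length spectrum were arithmetic, $Z_U$ would have an imaginary period, contradicting the bound just obtained. So the length spectrum is non-arithmetic. Then (S2) takes care of bounded values of $b$, and the assertion on $Z_U$ follows.

Now let $P>0$, and write $l_p(\gamma)$ for the primitive length of $\gamma$. The measure
$$\nu=\sum_{\gamma\in\cL}l_p(\gamma)e^{U(\gamma)-Pl(\gamma)}\delta_{l(\gamma)}$$
has Laplace transform $-Z_U'(P+s)/Z_U(P+s)=1/s+G(s)$. The function $G$ is analytic near $\{\Re s\ge0\}$. By Cauchy's estimates, $G$ and $G'$ are $O((1+|s|)^A)$ on $0\le\Re s\le1$, for some $A>0$. Let $\chi$ be a smooth probability density supported in $[-1,1]$, and let $\chi_\kappa(t)=\kappa^{-1}\chi(t/\kappa)$ for $0<\kappa<1$. Fourier inversion and one integration by parts give, for $t\ge1$,
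$$\nu*\chi_\kappa(t)=1+\frac1{2\pi}\int_\R G(ib)\hat\chi(\kappa b)e^{ibt}\,db=1+O(t^{-1}\kappa^{-A-1}).$$
Multiply by $e^{Pt}$ and integrate up to $T\pm\kappa$. Since $\nu$ is positive, we obtain
$$\sum_{\gamma\in\cL_T}l_p(\gamma)e^{U(\gamma)}=\frac{e^{PT}}P\big(1+O(\kappa+T^{-1}\kappa^{-A-1})\big).$$
We take $\kappa=T^{-\delta}$ with $\delta=1/(A+2)$. By \eqref{eq:gap}, the series $\sum e^{U(\gamma)-sl(\gamma)}$ over the non-primitive geodesics converges for some $s\in(0,P)$. These geodesics thus contribute an exponentially smaller term, and partial summation over the primitive ones finishes the proof. \qed

\subsection{Proof of Corollary \ref{cor:GN}}
Take $W=-\frac12W_{SBR}$. As observed in \cite[\S 4]{rst}, the eigenvalues of $\cP_\gamma$ on $E^s$ and of $\cP_\gamma^{-1}$ on $E^u$ have modulus at most $e^{-cl(\gamma)}$. Therefore
$$|\det(I-\cP_\gamma)|^{-1/2}=e^{U(\gamma)}\big(1+O(e^{-cl(\gamma)})\big),$$
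and the corollary follows from Theorem \ref{th:WPOT}. \qed

\section{Conformally compact manifolds with arithmetic length spectrum}
Let $\Sigma$ be as in Theorem \ref{th:Arith}. We work on $M=\bbH^3/\Gamma=\Sigma\times\R$, whose hyperbolic metric is $g_0=dz^2+\cosh^2z\,g_\Sigma$. Its non-wandering set $\Omega_0$ lies in $S\Sigma$, where we identify $\Sigma$ with $\Sigma\times\{0\}$. We shall prove the following more precise form of Theorem \ref{th:Arith}.

\begin{theorem}\label{th:Family}
For every $\eps>0$ there are a non-empty open box $I\subset(0,\infty)^d$ and vectors $\mathbf n(\gamma)\in\Z_{\ge0}^d$, indexed by the non-trivial free homotopy classes of $M$ and not all proportional, with the following property. For every $\ell\in I$ there is a smooth negatively curved metric $g_\ell$ such that:
\begin{enumerate}
\item $g_\ell-g_0$ is supported in a compact set depending only on $\Sigma$, and $\|g_\ell-g_0\|_{C^2}\le\eps$;
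\item the closed geodesic of $g_\ell$ in the class $\gamma$ has length $\mathbf n(\gamma)\cdot\ell$.
\end{enumerate}
\end{theorem}

These lengths are the periods of a suspension with locally constant roof, as in the slowly mixing Axiom A flows of Ruelle \cite{ru83} and Pollicott \cite{po85}. By Lemma \ref{lem:Stokes}, a geodesic flow can behave in this way only if the stable and unstable directions occupied by $\Omega$ are orthogonal for $d\alpha$. Our first perturbation turns each of these directions by almost $\pi/4$, in opposite senses. At small scales, the geodesics of $\Omega$ then nearly follow the gradient lines of functions with unit gradient. The second perturbation is conformal, and it makes this exact.

There are three small parameters. We choose first $\eps$, then $\eta<\eps$, and finally $r<\eta$, each small enough in terms of the previous ones. \emph{The constants $C$, $c$ and those implied by $O(\cdot)$ and $\asymp$ do not depend on these parameters.} It suffices to obtain the bound $C\eps$ in (1).

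\subsection{Twisting the non-wandering set}
Let $j$ be the rotation by $\pi/2$ in $T\Sigma$. The following lemma is an imaginary version of Thurston's strip deformations, which lengthen all closed geodesics of $\Sigma$ (see \cite{dgk}).

\begin{lemma}\label{lem:BY}
There are a symmetric $2$-tensor $B$ and a vector field $Y$ on $\Sigma$, smooth and compactly supported, such that $d^\nabla B=0$ near the convex core and the quadratic form
$$Q(v)=B(v,jv)+\langle\nabla_vY,jv\rangle$$
is positive at every $v\in\Omega_0$.
\end{lemma}
\begin{proof}
Let $p\in\bbH^2$. The limit set is closed and nowhere dense in the circle, so some geodesic through $p$ has neither end point in it. Take positively oriented Fermi coordinates in which this geodesic is $\{x=0\}$ and $g_\Sigma=dx^2+\cosh^2x\,dy^2$. The function $q=\cosh x\sinh y$ satisfies $\nabla^2q=q\,g_\Sigma$. Let $\chi(x)$ be smooth and non-decreasing, with $\chi'(0)>0$ and $\chi'$ supported near $0$. Put
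$$B_p=\nabla^2(\chi q)-\chi q\,g_\Sigma,\qquad Y_p=-q\nabla\chi.$$
Both vanish outside the support of $\chi'$. In curvature $-1$, every tensor of the form $\nabla^2f-fg_\Sigma$ satisfies the Codazzi equation, so $d^\nabla B_p=0$. The associated quadratic form is
$$Q_p(v)=\langle\nabla_v(\chi\nabla q),jv\rangle=\chi'(x)\,dx(v)\,dq(jv).$$
On $\{x=0\}$ we have $dx(v)\,dq(jv)=\cosh y\,dx(v)^2$, which is positive on the lift of $\Omega_0$. The strip $\{|x|\le1\}$ meets the closed $1$-neighbourhood $\mathcal N$ of the convex hull of the limit set in a compact set. So if the support of $\chi'$ is small enough, then $Q_p\ge0$ on the lift of $\Omega_0$, with strict inequality over a neighbourhood of $p$.

The sums of the $\Gamma$-translates of $B_p$ and $Y_p$ are locally finite on $\mathcal N$. By compactness of $\Omega_0$, it suffices to add these sums for finitely many points $p$, and to cut off away from the convex core.
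\end{proof}

We regard $Q$ as a symmetric $2$-tensor. Fix a compactly supported function $\vartheta$ on $\R$ equal to $1$ near $0$, and define
$$g=g_0+\eta\,\vartheta(z)\,(2zB+4\lambda z^2Q),\qquad\lambda=\frac1{\cos2\eps}.$$
Until the end of \S\ref{sec:conf}, all geometric objects refer to $g$, and $\Omega=\Omega(g)$. The curvature of $g$ is $-1+O(\eta)$, and its derivatives are uniformly bounded. A geodesic of $g$ has geodesic curvature $O(\eta)$ for $g_0$, so it is $O(\eta)$-close in the $C^1$ sense to the hyperbolic geodesic with the same end points. In particular, $\Omega$ lies within $O(\eta)$ of $\Omega_0$.

Let $\nu=\pa_z+\eta Y$. For $v$ near $\Omega_0$, let $e_2(v)$ be the normalized projection of $\nu$ to $v^\perp$. Complete it to an orthonormal frame $(v,e_1,e_2)$ oriented like $(v,jv,\pa_z)$. Along geodesics we have $e_2'=\omega e_1$ and $e_1'=-\omega e_2$, where $\omega=\langle\nabla_v\nu,e_1\rangle/\langle\nu,e_2\rangle$. Let $R_v=R(\cdot,v)v$. We claim that on $\Omega$, in the frame $(e_1,e_2)$,
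\begin{equation}\label{eq:coeff}
\omega=\eta Q(v)+O(\eta^2),\qquad R_v=-I-4\lambda\eta Q(v)\begin{pmatrix}0&0\\0&1\end{pmatrix}+O(\eta^2).
\end{equation}
For $\eta=0$ we have $\omega=0$ and $R_v=-I$ at every $v$, since $\nabla_v\pa_z=\tanh z\,(v-dz(v)\pa_z)$. Both quantities are smooth in $(\eta,v)$, so it is enough to check \eqref{eq:coeff} for $v\in\Omega_0$. The surface $\{z=0\}$ has induced metric $g_\Sigma$ and shape operator $\nabla\pa_z=\eta B$, which gives the formula for $\omega$. The Gauss, Codazzi and Riccati equations of this surface give, respectively,
$$\langle R_vjv,jv\rangle=-1+O(\eta^2),\quad\langle R_vjv,\pa_z\rangle=0,\quad\langle R_v\pa_z,\pa_z\rangle=-1-4\lambda\eta Q(v)+O(\eta^2).$$
As $(e_1,e_2)=(jv,\pa_z)+O(\eta)$, the claim follows.

We write a vector of $T(SM)$ as the pair $(J,J')$ of its horizontal and vertical parts. By Riccati comparison, $J'=J+O(\eta|J|)$ on $E^u$ and $J'=-J+O(\eta|J|)$ on $E^s$. We identify $E^u_v$ with $v^\perp$ through $\xi=J+J'$, and write $\xi=|\xi|(\cos\psi\,e_1+\sin\psi\,e_2)$.

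Let $e_\pm=(e_1\mp e_2)/\sqrt2$, and define a symmetric endomorphism $A_v$ by
$$A_vv=0,\qquad A_ve_\pm=\pm e_\pm.$$
Since $e_1(-v)=-e_1(v)$ and $e_2(-v)=e_2(v)$, we have $e_\pm(-v)=-e_\mp(v)$. Hence
\begin{equation}\label{eq:flip}
A_{-v}=-A_v.
\end{equation}

\begin{lemma}\label{lem:cone}
Let $\xi\in E^u_v$ satisfy $|\psi|\le\pi/8$. Then $|d\Phi_{-t}\xi|\asymp\|d\Phi_{-t}|E^u_v\|\,|\xi|$ for all $t\ge0$. If $t$ is large enough in terms of $\eps$ and $\eta$, the angle between $d\Phi_{-t}\xi$ and $e_+$ is at most $2\eps$.
\end{lemma}
\begin{proof}
By the Jacobi equation and \eqref{eq:coeff}, the coordinates of $d\Phi_t\xi$ satisfy
$$\dot\xi_1=\xi_1-\eta Q\xi_2+O(\eta^2|\xi|),\qquad\dot\xi_2=\xi_2+\eta Q\xi_1+2\lambda\eta Q\xi_2+O(\eta^2|\xi|).$$
Therefore
$$\dot\psi=\eta Q\,(1+\lambda\sin2\psi)+O(\eta^2).$$
We have $Q\ge c$ on $\Omega$. The factor $1+\lambda\sin2\psi$ is negative at $-\frac\pi4$ and positive on $[-\frac\pi4+2\eps,\frac\pi4]$. So for small $\eta$, the backward flow preserves the cone $|\psi|\le\frac\pi4$, and after a uniform time maps it into $-\frac\pi4\le\psi\le-\frac\pi4+2\eps$. This is the second assertion.

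The invariant cone is the positive quadrant of the basis $(e_+,e_-)$, so the matrix of $d\Phi_{-t}$ in these bases has non-negative entries. Both coordinates of $\xi$ are at least $|\xi|\sin\frac\pi8$, and the first assertion follows.
\end{proof}

\subsection{The non-wandering set at small scales}
Cut the convex core of $\Sigma$ into a disc along disjoint geodesic arcs orthogonal to its boundary, and extend these arcs through the funnels. Let $D\subset M$ be the product of their union with $\R$, and put $\Omega_D=\Omega\cap\pi^{-1}D$. We call the components of the lift of $D$ to $\tilde M$ \emph{walls}. They divide $\tilde M$ into fundamental domains, whose adjacency graph is a tree.

A lifted geodesic of $\Omega$ meets each wall at most once, uniformly transversally, and within a part of the wall of bounded diameter. This is clear for $\Omega_0$, and it persists for small $\eta$. A \emph{strand} is an oriented segment of a geodesic of $\Omega$ between two consecutive crossings of $D$. The lengths of the strands lie in a fixed interval $[c,L]$.

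An \emph{$r$-chain} is a finite sequence whose consecutive points are at distance at most $r$. The second part of the next proposition says that $\Omega_D$ is uniformly disconnected, in the sense of \cite{ds}.

\begin{prop}\label{prop:small}
There is $r_0=r_0(\eps,\eta)>0$ with the following properties.
\begin{enumerate}
\item If $v,w\in\Omega$, $d(v,w)\le r_0$ and $w-v=(J,J')$, then $|J'-A_vJ|\le C\eps\,d(v,w)$. In particular, $d(v,w)\le2d(\pi v,\pi w)$.
\item For $r\le r_0$, every $r$-chain in $\Omega_D$ has diameter at most $Cr$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho>0$ be a small constant depending only on $\Sigma$, and assume $\eta\le\rho^2$. Consider first a vector $w\in W^u_{loc}(v)\cap\Omega$ with $0<d(v,w)\ll\rho$. Let $T=T(v,w)$ be the first time at which $d(\Phi_Tv,\Phi_Tw)=\rho$, and put $y(t)=\Phi_{T-t}w-\Phi_{T-t}v$. We have
$$|y(t)|\le C\rho e^{-0.9t},\qquad y(t+s)=d\Phi_{-s}y(t)+O(|y(t)|^2)\quad\text{for }0\le s\le1.$$
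Apply $\Pi^u$, and transport the errors to $\Phi_Tv$. Since $\|d\Phi_t\|\le Ce^{1.1t}$, the transported errors are dominated by a geometric series. Thus
$$\Pi^u(w-v)=d\Phi_{-T}\,\xi,\qquad\xi=\Pi^uy(0)+O(\rho^2)\in E^u_{\Phi_Tv}.$$
The functions $z\circ\pi$ and $v\mapsto dz(v)$ are $O(\eta)$ on $\Omega$. So the components along $e_2$ of both parts of $y(0)$ are $O(\rho^2)$, while $|\xi|\asymp\rho$. For $\rho$ small, Lemma \ref{lem:cone} applies to $\xi$ or to $-\xi$. It yields
\begin{equation}\label{eq:size}
d(v,w)\asymp\|d\Phi_{-T}|E^u_{\Phi_Tv}\|.
\end{equation}
It also shows that $\Pi^u(w-v)$ makes an angle at most $2\eps$ with the line $\R e_+$, provided that $d(v,w)$ is so small that $T$ is large.

Since $A_ve_+=e_+$, and $J'=J+O(\eta|J|)$ on $E^u$, this proves the first inequality of (1) for $w\in W^u_{loc}(v)$. The map $v\mapsto-v$ exchanges stable and unstable leaves and sends $(J,J')$ to $(J,-J')$. By \eqref{eq:flip}, the inequality therefore holds for $w\in W^s_{loc}(v)$. The expression $J'-A_vJ$ is linear and vanishes on $E^0_v$, so the general case follows from \eqref{eq:prod}. The second inequality of (1) follows because $\|A_v\|=1$.

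We turn to (2). For nearby $v,w\in\Omega_D$, lifted to the same wall, let $m(v,w)$ be the number of walls crossed by both forward rays. The tree structure gives
$$m(v,w')\ge\min\big(m(v,w),m(w,w')\big).$$
The time at which the ray of $v$ crosses the last common wall is $T(v,w^u)+O(1)$. Indeed, two geodesics cross the same walls as long as they are $\rho$-close. Conversely, the geodesics of $v$ and $w^u$ are at bounded distance at a common wall, and they converge exponentially in backward time. Hence $m(v,w)\ge m(v,w')$ implies $T(v,w^u)\ge T(v,w'^u)-C$. By \eqref{eq:size} and the submultiplicativity of norms,
\begin{equation}\label{eq:qs}
m(v,w)\ge m(v,w')\quad\Longrightarrow\quad d(v,w^u)\le C\,d(v,w'^u).
\end{equation}

Let $(v_i)$ be an $r$-chain in $\Omega_D$ of small diameter $\delta$. Choose $i$ such that $m(v_i,v_{i+1})$ is minimal. Then $m(v_i,v_k)\ge m(v_i,v_{i+1})$ for every $k$. So \eqref{eq:qs} and \eqref{eq:prod} give $|\Pi^u(v_k-v_i)|\le Cr+o(\delta)$. By continuity of $\Pi^u$, a bound of the same form holds for any two points of the chain. Reversing time gives the same bound for $\Pi^s$. As $\pi^{-1}D$ is transverse to the flow, we find $\delta\le Cr+o(\delta)$. Thus $\delta\le2Cr$, provided that $\delta$ is small in terms of $\eps$ and $\eta$. Finally, an $r$-chain of diameter greater than $2Cr$ contains one with diameter in $(2Cr,2Cr+r]$, and this is impossible for small $r$.
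\end{proof}

A conformal factor is a function on $M$, so it acts at once on all the geodesics through a point. We shall place our perturbation away from the crossings of $\Omega$ with itself. Let
$$X=\{v\in\Omega:\ \pi w=\pi v\text{ for some }w\in\Omega\setminus\{v,-v\}\}.$$

\begin{lemma}\label{lem:free}
There is a smooth function $\zeta:SM\to[0,1]$, vanishing near $X\cup\pi^{-1}D$, whose integral along every strand is at least half the length of that strand.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:small}(1), distinct vectors of $\Omega$ with the same base point are at distance at least $r_0$. So $X$ is compact. We claim that for every strand $\beta$, the set of $t$ with $\dot\beta(t)\in X$ has measure zero.

Let $w\in\Omega\setminus\{\pm\dot\beta(t_0)\}$ be based at $\beta(t_0)$. By compactness, it suffices to treat the set $E$ of times $t$ near $t_0$ for which some $w_t\in\Omega$ near $w$ is based at $\beta(t)$. We have $d(w_t,w_{t'})\le2|t-t'|$. The horizontal part of $w_{t'}-w_t$ is $(t'-t)\dot\beta(t)+o(|t'-t|)$, which makes a definite angle with the line $\R w_t$. Hence flowing $w_t$ to a wall defines a bi-Lipschitz embedding of $E$ in $\Omega_D$. If $E$ had a Lebesgue density point, then for every $K$ it would contain $r$-chains of diameter at least $Kr$, with $r$ arbitrarily small. This contradicts Proposition \ref{prop:small}(2), and proves the claim.

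Take smooth functions $\zeta_i\ge0$ which vanish near $X\cup\pi^{-1}D$ and increase to the indicator function of its complement. Their integrals along each strand increase to its length. The space of strands is compact, so the convergence is uniform by Dini's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{th:Family}}\label{sec:conf}
The metric $g$ and the function $\zeta$ are now fixed, and $r$ is small in terms of them.

\medskip\noindent\emph{Step 1: types of strands.}
Two points of $\Omega_D$ belong to the same \emph{cluster} if they are joined by an $r$-chain in $\Omega_D$. There are finitely many clusters. They have diameter at most $Cr$ and mutual distances greater than $r$. The map $v\mapsto-v$ permutes them and fixes none. Choose a vector $v_\cC$ in each cluster $\cC$, with $v_{-\cC}=-v_\cC$.

The \emph{type} of a strand is the pair $k=(\cC,\cC')$ of clusters which contain its initial and final vectors. The reversed strand has type $\bar k=(-\cC',-\cC)$. Strands of the same type are $O(r)$-close in $SM$, so $\bar k\ne k$. Select one type from each pair $\{k,\bar k\}$, and let $d$ be the number of selected types.

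We lift all strands to the closure of one fundamental domain. Let $S_k\subset\tilde M$ be the union of the strands of type $k$, and let $\beta_k$ be one of them.

\medskip\noindent\emph{Step 2: local solutions of the eikonal equation.}
For $v=v_\cC$, lifted to $\tilde M$, let $u_\cC$ solve
$$|du_\cC|=1,\qquad\nabla u_\cC(\pi v)=v,\qquad u_\cC(\exp y)=\tfrac12\langle A_vy,y\rangle\quad\text{for small }y\in v^\perp.$$
By \eqref{eq:flip}, $u_{-\cC}=-u_\cC$. Along the geodesic of $v$, the Hessian $H$ of $u_\cC$ on the normal plane solves $H'+H^2+R=0$. On that plane, $A_{\Phi_tv}$ satisfies $A'=O(\eta)$ and $A^2=I$, while $R=-I+O(\eta)$. Hence $H=A_{\Phi_tv}+O(\eta)$ for $|t|\le2L$. In particular there are no focal points. By the method of characteristics, $u_\cC$ is defined, with uniformly bounded derivatives, on a tube of fixed radius about this segment.

Let $\beta$ be a strand which starts or ends in $\cC$. Its tangent vectors are within $O(r)$ of the orbit of $v$. For $y\perp\dot\beta(t)$ with $|y|=O(r)$, Taylor's formula and Proposition \ref{prop:small}(1) give
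\begin{equation}\label{eq:jet}
\nabla u_\cC=\dot\beta(t)+A_{\dot\beta(t)}y+O(\eps r),\qquad\nabla^2u_\cC=A_{\dot\beta(t)}+O(\eps)\qquad\text{at }\exp_{\beta(t)}y.
\end{equation}
Here tangent spaces are identified by parallel transport. The estimate remains valid slightly beyond the ends of $\beta$.

\medskip\noindent\emph{Step 3: interpolation along a strand.}
Let $k=(\cC,\cC')$ be a selected type, and let $t$ be the longitudinal Fermi coordinate along $\beta_k$. Put $u^0=u_\cC$ and $u^1=u_{\cC'}+\ell_k$. The constant $\ell_k$ is any element of the open interval $I_k$ defined by
$$|u^1-u^0|<\eps r^2\quad\text{at }\beta_k(0).$$
This interval is within $O(r)$ of the length of $\beta_k$. We set $I=\prod_kI_k$.

Let $f$ be the restriction of $u^1-u^0$ to the disc $\{t=0\}$. Both $u^0$ and $u^1$ satisfy \eqref{eq:jet} along $\beta_k$. Hence, within distance $O(r)$ of $\beta_k(0)$,
$$|\nabla^if|\le C\eps r^{2-i},\qquad i=0,1,2.$$

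For $0\le\theta\le1$, let $u^\theta$ be the solution of $|du^\theta|=1$ which equals $u^0+\theta f$ on this disc and whose gradient is close to $\dot\beta_k$. The $2$-jet of these data at the centre is $O(\eps)$-close to that of $u^0$. So $u^\theta$ is defined on a tube of fixed radius about $\beta_k$, with uniformly bounded derivatives in $\theta$ and in the point $p$.

Differentiating the equation in $\theta$ shows that $\pa_\theta u^\theta$ is constant along the gradient lines of $u^\theta$. Thus $\pa_\theta u^\theta(p)=f(q(\theta,p))$, where $q(\theta,p)$ is the point at which the gradient line through $p$ meets the disc. The map $q$ has bounded derivatives. It sends points within $O(r)$ of $\beta_k$ to points within $O(r)$ of $\beta_k(0)$. At such points, the derivatives of order $i\le2$ of $\pa_\theta u^\theta(p)$ in $(\theta,p)$ are therefore $O(\eps r^{2-i})$.

Let $\chi(t)=\int_0^t\zeta(\dot\beta_k)\big/\int_{\beta_k}\zeta$, extended by constants beyond the ends of $\beta_k$. By Lemma \ref{lem:free}, $0\le\chi'\le C$. The higher derivatives of $\chi$ depend on $\eps$ and $\eta$, but they are bounded independently of $r$ and $k$. Define
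$$u_k(p)=u^{\chi(t(p))}(p),\qquad G(p)=\pa_\theta u^\theta(p)\big|_{\theta=\chi(t(p))}.$$
Then $u_k=u_\cC$ near the beginning of $\beta_k$, and $u_k=u_{\cC'}+\ell_k$ near its end. With $\theta=\chi(t)$, we have $du_k=du^\theta+\chi'G\,dt$, and so
$$|du_k|^2-1=2\chi'G\,\langle du^\theta,dt\rangle+\chi'^2G^2|dt|^2.$$
When this is differentiated at most twice, every term containing $\chi''$ or $\chi'''$ carries an additional factor $r$. For $r$ small, we obtain, within distance $O(r)$ of $\beta_k$,
\begin{equation}\label{eq:defect}
\big|\nabla^i(|du_k|^2-1)\big|\le C\eps r^{2-i}\quad(i=0,1,2),\qquad\nabla u_k=\nabla u_\cC+O(\eps r).
\end{equation}
Moreover, $|du_k|=1$ wherever $\zeta(\dot\beta_k(t))=0$.

For the reversed type we put $\ell_{\bar k}=\ell_k$ and $u_{\bar k}=\ell_k-u_k$. This function equals $u_{-\cC'}$ near the beginning of the reversed strand, and $u_{-\cC}+\ell_{\bar k}$ near its end.

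\medskip\noindent\emph{Step 4: the metric.}
Let $c_1>0$ be a small constant. Choose $\vartheta_k$ equal to $1$ on the $c_1r$-neighbourhood of $S_k$ and supported in its $2c_1r$-neighbourhood, with $|\nabla^i\vartheta_k|\le Cr^{-i}$ for $i\le2$. Put
$$F_k=\vartheta_k\,(|du_k|^2-1).$$
This function vanishes near the walls, so we may regard it as a smooth function on $M$. By \eqref{eq:defect}, $\|F_k\|_{C^2}\le C\eps$.

We claim that for distinct selected types $k$ and $k'$, the support of $F_k$ does not meet the $2c_1r$-neighbourhood of $S_{k'}$. Otherwise there are vectors $v$ and $w$, tangent to strands of types $k$ and $k'$, such that $d(\pi v,\pi w)\le4c_1r$ and $v$ is within $O(r)$ of $\Omega\cap\supp\zeta$. This compact set is disjoint from $X$. So for $r$ small, one of the vectors $\pm w$ is within $r_0$ of $v$. By Proposition \ref{prop:small}(1), it is then within $8c_1r$ of $v$. The distance from $\pi v$ to the walls is bounded below independently of $r$. Hence the strands through these two vectors have initial vectors within $Cc_1r$ of each other, and likewise final vectors. We fix $c_1$, depending only on $\Sigma$, such that $Cc_1<1$. Then the two strands have the same type. So $k'\in\{k,\bar k\}$, which proves the claim.

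Define
$$g_\ell=\Big(1+\sum_kF_k\Big)g,$$
the sum being over the selected types. The $F_k$ have disjoint supports, so $\|g_\ell-g_0\|_{C^2}\le C\eps$, and $g_\ell$ is negatively curved. This proves (1). On the $c_1r$-neighbourhood of $S_k$ we have $g_\ell=|du_k|^2g$, so $u_k$ and $u_{\bar k}$ have unit gradient for $g_\ell$ there.

\medskip\noindent\emph{Step 5: the closed geodesics.}
Let $\gamma$ be a closed geodesic of $g$, made of strands of types $k_1,\dots,k_m$. Consider the tube of radius $c_1r$ about a lift of $\gamma$. Along the $i$-th strand, let $u$ be the appropriate translate of $u_{k_i}+\ell_{k_1}+\dots+\ell_{k_{i-1}}$. By Step 3, these functions agree near the walls. They extend to a smooth function $u$ on the whole tube, which increases by $\ell_{k_1}+\dots+\ell_{k_m}$ under the deck transformation of $\gamma$. By Step 4, $u$ has unit gradient for $g_\ell$. Its gradient lines are therefore geodesics of $g_\ell$, with arc length $u$. As unparametrized curves, they are also its gradient lines for $g$.

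Use the coordinates $\exp_{\gamma(t)}(y_+e_++y_-e_-)$ in the tube. The frame $e_\pm$ is periodic and rotates with speed $O(\eta)$. By \eqref{eq:jet} and \eqref{eq:defect}, the gradient lines are the solutions of
$$\frac{dy_\pm}{dt}=\pm y_\pm+E_\pm(t,y),\qquad|E_\pm|\le C\eps r,$$
where $E_\pm$ is smooth and $l(\gamma)$-periodic in $t$. Consider the map
$$y\longmapsto\Big(-\int_t^\infty e^{t-s}E_+(s,y(s))\,ds,\ \int_{-\infty}^te^{s-t}E_-(s,y(s))\,ds\Big).$$
If $2C\eps<c_1$, it is a continuous compact self-map of the set of continuous $l(\gamma)$-periodic functions with $|y|\le c_1r$. Schauder's theorem provides a fixed point, which is a periodic gradient line.

This line projects to a closed geodesic of $g_\ell$, freely homotopic to $\gamma$, of length $\ell_{k_1}+\dots+\ell_{k_m}$. It is the only one in its class, since $g_\ell$ is negatively curved. This proves (2), where $\mathbf n_k(\gamma)$ is the number of strands of $\gamma$ of type $k$ or $\bar k$.

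Finally, fix two closed geodesics of $g$ with different images. For $r$ small they have no type in common, even up to reversal. So their vectors $\mathbf n(\gamma)$ are not proportional. \qed

\subsection{Proof of Theorem \ref{th:Arith}}\label{sec:dim}
Choose $\ell\in I$ with rational coordinates, and let $q$ be a common denominator. All closed geodesics of $g_\ell$ have length in $\frac1q\Z$. This settles the case $n=2$.

For $n\ge3$, we have $\bbH^{n+1}/\Gamma=M\times\bbH^{n-2}$, with metric $\hat g_0=\cosh^2\!\rho\;g_0+g_{\bbH^{n-2}}$. Here $\rho$ is the distance to a point $o\in\bbH^{n-2}$, and $\bbH^1=\R$. Put
\begin{equation}\label{eq:ext}
\hat g_\ell=\hat g_0+\vartheta(\rho)(g_\ell-g_0).
\end{equation}
This perturbation is compactly supported, and its $C^2$ norm is $O(\eps)$. The point reflection at $o$ is an isometry of $\hat g_\ell$. So $M\times\{o\}$ is a totally geodesic copy of $(M,g_\ell)$, and it carries the whole fundamental group. It therefore contains all closed geodesics, and $\hat g_\ell$ has the same length spectrum as $g_\ell$. \qed

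\section{Optimality of the pressure condition}
The metrics in this section agree with a convex co-compact hyperbolic metric outside a compact set, so they are conformally compact.

\subsection{Proof of Theorem \ref{th:Sharp}}
We can choose $\Sigma$ with entropy $h_\Sigma>2t$. Indeed, take a pair of pants with short boundary geodesics, and attach funnels. Consider the function which equals $1$ on the core and decreases linearly to $0$ at distance one from it. Its Rayleigh quotient is small, so the bottom $\lambda_0$ of the spectrum is small. By Sullivan \cite{sul}, $\lambda_0=h_\Sigma(1-h_\Sigma)$ if $h_\Sigma>\frac12$, and $\lambda_0=\frac14$ otherwise. Hence $h_\Sigma$ is close to $1$.

Let $n=2$, and let $\eps\to0$ in Theorem \ref{th:Family}. Uniformly in $\ell$, we have $h(g_\ell)\to h_\Sigma$, and the positive Lyapunov exponents of all invariant measures tend to $1$. The integral of $W_{SBR}$ is the integral of the sum of these exponents. Therefore
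$$\wp(-tW_{SBR})\ge h_\Sigma-2t-o(1)>0.$$

Let $n\ge3$, and choose $\kappa\in(0,1)$ with $h_\Sigma>t(2+(n-2)\kappa)$. We first weaken the curvature of $\hat g_0$ normal to $M$. Take a smooth even function $f_1$, equal to $\cosh$ outside $[-1,1]$, such that
$$f_1''>0,\qquad f_1(0)=1,\qquad f_1''(0)=\kappa^2.$$
To obtain it, lower the second derivative of $\cosh$ very near $0$, and restore its two integrals against $1$ and $\rho$ over $[0,1]$ by a small change elsewhere.

For $0\le s\le1$, the function $f_s=(1-s)\cosh\rho+sf_1(\rho)$ has positive definite Hessian on $\bbH^{n-2}$. By the warped product formula of Bishop and O'Neill \cite[\S 7]{bo}, the metrics $f_s^2g_0+g_{\bbH^{n-2}}$ have negative curvature. They are hyperbolic for $\rho\ge1$, and $g_0$ is locally homogeneous, so their curvature has a uniform negative upper bound.

Now replace $s$ by a compactly supported function on $M$, equal to $1$ on a large neighbourhood of the convex core, with very small gradient and Hessian. A slowly varying function of the logarithm of a boundary defining function will do. At each point, the $2$-jet of the resulting metric $\hat g$ is close to that of a metric with constant $s$. So $\hat g$ has pinched negative curvature, and it equals $\hat g_0$ outside a compact set.

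Define $\hat g_\ell$ by \eqref{eq:ext}, with $\hat g$ in place of $\hat g_0$. For small $\eps$ it is negatively curved. As in \S\ref{sec:dim}, it has the same closed geodesics, and hence the same non-wandering set, as $g_\ell$. Along this set, the Jacobi equation splits into a part tangent to $M$ and a normal part, whose curvature operator is $-\kappa^2I+O(\eps)$. Thus
$$\wp(-tW_{SBR})\ge h_\Sigma-t\big(2+(n-2)\kappa\big)-o(1)>0.$$

In every dimension we now have a family of metrics in the required class, indexed by $\ell\in I$, with lengths $\mathbf n(\gamma)\cdot\ell$. A rational $\ell$ gives (1).

For (2), let $G_m$ be the set of $\ell\in I$ such that, for some $T>m$, no length lies in $[T,T+\sqrt{\varrho(T)}]$. This set is open, and it contains all rational points of $I$. Choose $\gamma_1,\gamma_2$ with $\mathbf n(\gamma_1)$ and $\mathbf n(\gamma_2)$ not proportional. The ratio of their lengths is irrational for $\ell$ outside countably many hyperplanes. By Baire's theorem, some $\ell\in\bigcap_mG_m$ has non-arithmetic length spectrum.

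For this metric there are arbitrarily large $T$ such that $\#\cL_T=\#\cL_{T+\sqrt{\varrho(T)}}$. Between these two times, $e^{hT}/hT$ is multiplied by $1+(h+o(1))\sqrt{\varrho(T)}$. So the relative error cannot be $O(\varrho(T))$. \qed

\subsection{Concluding remarks}
In dimension three, the examples above have curvature arbitrarily close to $-1$ and entropy arbitrarily close to $1$. So in that dimension the sufficient condition $h(g)>nb/2$ is optimal as well. The gaps used in the proof of Theorem \ref{th:Sharp}(2) also exclude any rate when the main term is replaced by $\operatorname{li}(e^{hT})$. The refinements of the prime orbit theorem anticipated in the concluding remarks of \cite{rst} thus cannot hold for all convex co-compact manifolds.

We have not decided the borderline case $\wp(-\frac12W_{SBR})=0$, nor whether the error term in Theorem \ref{th:WPOT} can be made exponentially small. Our examples use cut-off functions and are close to the hyperbolic metric only in the $C^2$ topology. Whether a real-analytic metric can have arithmetic length spectrum is left open.

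\end{document}
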